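\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introbeta}{Theorem \ref{thm:beta}}
\newtheorem*{intromatroid}{Corollary \ref{cor:matroid}}
\newtheorem*{introcorr}{Corollary \ref{cor:correlation}}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{{\mathbf M}}
\newcommand{\LVT}{LV\mathcal T}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

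\title{Ultra-log-concavity for Tutte polynomials of morphisms of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pair of quadratic inequalities for the coefficients in $z$ of the Las Vergnas Tutte polynomial $\LVT(x,y,z)$ of a morphism of matroids, for all $(x,y)$ in the unit square. They imply ultra-log-concavity and settle a conjecture of Dinu, Eur, and Seynnaeve in a stronger form. At two corners of the square, they sharpen the log-concavity theorem of Adiprasito, Huh, and Katz and the strongest form of Mason's conjecture. As an application, the elements of a random independent set of any matroid are negatively correlated on average.
\end{abstract}

\maketitle

\section{Introduction}

The Tutte polynomial $T_M(x,y)$ specializes to two sequences whose growth has been studied for more than fifty years. For a matroid $M$ of rank $r$ on $[n]=\{1,\ldots,n\}$, they are given by
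\[
T_M(z+1,0)=\sum_{k=0}^r w_k z^{r-k} \qquad\text{and}\qquad T_M(z+1,1)=\sum_{k=0}^r I_k z^{r-k}.
\]
The $w_k$ are the unsigned coefficients of the characteristic polynomial, and $I_k$ counts the independent sets of size $k$. The conjectures of Heron, Rota, and Welsh and of Mason are now the following theorem.

\begin{thm}\label{thm:classical}
(1) \cite{AHK18} The sequence $w_k$ is log-concave.

(2) \cite{ALOV24, BH20} The sequence $I_k$ is \textbf{ultra-log-concave}, that is, $I_k/\binom nk$ is log-concave.
\end{thm}

The two parts were proved by different methods. We show that they follow from a single inequality that is sharper than both, and whose natural setting is that of morphisms of matroids.

\medskip
Let $M_1$ and $M_2$ be matroids on $[n]$ of ranks $r_1$ and $r_2$, with rank functions $r_1(\cdot)$ and $r_2(\cdot)$. The pair $\MM=(M_1,M_2)$ is a \textbf{morphism of matroids}, or a \textbf{matroid quotient}, if $r_2(S)-r_1(S)$ is a weakly increasing function of $S\subseteq[n]$.

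\begin{defn}\cite{LV80}
The \textbf{Las Vergnas Tutte polynomial} of a morphism $\MM$ is
\[
\LVT_\MM(x,y,z):=\sum_{S\subseteq[n]}(x-1)^{r_1-r_1(S)}(y-1)^{|S|-r_2(S)}z^{r_2-r_2(S)-(r_1-r_1(S))}.
\]
We define $c_k=c_k(x,y)$ by $\LVT_\MM(x,y,z)=\sum_{k=r_1}^{r_2}c_k\,z^{r_2-k}$.
\end{defn}

Three cases of the sequence $c_k$ have received attention.
\begin{itemize}
\item If $\MM=(U_{0,n},M)$, then $\LVT_\MM(x,y,z)=T_M(z+1,y)$. So $c_k(0,0)=w_k$ and $c_k(1,1)=I_k$.
\item The number $c_k(1,1)$ counts the $k$-subsets that span $M_1$ and are independent in $M_2$. Eur and Huh \cite{EH20} proved that this sequence is ultra-log-concave.
\item The numbers $c_k(0,0)$ are the unsigned coefficients of the \textbf{beta polynomial} of $\MM$, which Dinu, Eur, and Seynnaeve introduced in their $K$-theoretic study of $\LVT_\MM$. One can write
\begin{equation}\label{eqn:reduced}
\LVT_\MM(0,0,z)=(1+z)\sum_{k=r_1}^{r_2-1}b_k\,z^{r_2-1-k},
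\end{equation}
and $b_k$ is the sum of the beta invariants of the Higgs lifts of $\MM$ of ranks $k$ and $k+1$ \cite[Proposition 7.9]{DES21}. They conjectured that the sequence $b_k$, and hence $c_k(0,0)$, is log-concave \cite[Conjecture 7.10]{DES21}.
\end{itemize}

Our main theorem covers the whole square that has $(0,0)$ and $(1,1)$ as opposite corners.

\begin{intromain}
Let $\MM$ be a morphism of matroids on $[n]$, and let $(x,y)\in[0,1]^2$. The sequence $c_k$ is nonnegative and has no internal zeros, and for $r_1<k<r_2$ we have
\begin{align*}
k\,(c_k^2-c_{k-1}c_{k+1})&\geq c_{k-1}(c_k+c_{k+1}),\\
(n-k)\,(c_k^2-c_{k-1}c_{k+1})&\geq c_{k+1}(c_{k-1}+c_k).
\end{align*}
Moreover, the numbers $\widetilde c_k=c_k/\binom nk$ satisfy $\widetilde c_k^{\,2}\geq\widetilde c_{k-1}\widetilde c_{k+1}$. When $c_k\neq0$, equality holds here if and only if $\widetilde c_{k-1}=\widetilde c_k=\widetilde c_{k+1}$.
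\end{intromain}

All three inequalities are equalities for $(U_{0,n},U_{n,n})$. The square cannot be enlarged: at every other point of $\RR^2$, nonnegativity or ordinary log-concavity fails for some morphism (Proposition \ref{prop:sharp}). The same proof gives the conjecture of Dinu, Eur, and Seynnaeve.

\begin{introbeta}
The conclusions of Theorem \ref{thm:main} hold for the sequence $b_{r_1},\ldots,b_{r_2-1}$, with $n-1$ in place of $n$. In particular, $b_k/\binom{n-1}{k}$ is log-concave, and \cite[Conjecture 7.10]{DES21} is true.
\end{introbeta}

The first inequality in Theorem \ref{thm:main} does not involve the size of the ground set. For a single matroid it takes the following form.

\begin{intromatroid}
Let $M$ be a loopless matroid of rank $r$, and let $a_k$ be either $I_k$ or $w_k$. Then the ratios $m_k=ka_k/a_{k-1}$ satisfy
\[
m_{k+1}\leq m_k-1\qquad\text{for } 0<k<r.
\]
\end{intromatroid}

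For comparison, ultra-log-concavity says $m_{k+1}\leq m_k-\frac{m_k}{n-k+1}$, and one always has $m_k\leq n-k+1$. So the corollary improves both parts of Theorem \ref{thm:classical}. For independent sets, it says that the average nullity of the closure of an independent $k$-set weakly increases with $k$. Chan and Pak \cite{CP24} found a different refinement of Theorem \ref{thm:classical}.(2). They replace $n-k+1$ by the largest number of parallel classes in a contraction by an independent $(k-1)$-set. The corollary replaces it by the average number of non-loops in such a contraction.

\medskip
The improvement has a probabilistic consequence. Kahn \cite{Kah00} and Grimmett and Winkler \cite{GW04} conjectured that any two edges of a graph are negatively correlated in a uniformly random forest. We obtain the sum of these inequalities over all pairs, for every matroid.

\begin{introcorr}
Let $M$ be a matroid, let $\lambda>0$, and choose an independent set $I$ with probability proportional to $\lambda^{|I|}$. Then
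\[
\Var|I|\leq\frac{\EE|I|}{1+\lambda}\qquad\text{and}\qquad\sum_{e\neq f}\PP(e,f\in I)\leq\sum_{e\neq f}\PP(e\in I)\,\PP(f\in I).
\]
\end{introcorr}

The proof of the main theorems has two steps. In \S\ref{section:fundcomp}, we write $c_k$ as an intersection number $\int\Phi\,\alpha^i\beta^j$ on a permutohedral variety, where $\Phi$ is a class depending on $\MM$, $x$, and $y$ that satisfies the Hodge index theorem. This extends a formula of Huh and Katz \cite{HK12}. It builds on the tautological classes of Berget, Eur, Spink, and Tseng \cite{BEST23} and on their augmented versions \cite{EHL23}, which appear at $y=0$ and $y=1$ respectively. A different intersection formula for $\LVT_\MM$ is given in \cite{BEST23}, where the other conjecture of \cite{DES21} is proved.

The first step yields ordinary log-concavity. The sharper inequalities come from \S\ref{section:vectorfield}, which contains our main idea. Integration by parts along the vector field $\sum t_e^2\,\partial/\partial t_e$ produces a third divisor class $\delta$. Its products with $\alpha$ and $\beta$ are known exactly, and its square can be bounded. We then apply the Hodge index theorem to $\alpha$, $\beta$, and $\delta$ together.

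Background is collected in \S\ref{section:prelim}. The results above are deduced in \S\ref{section:inequalities}, and \S\ref{section:future} lists questions that we leave open.

\subsection{Notation}
We write $U_{r,n}$ for the uniform matroid and $M^*$ for the dual of $M$. Restriction, deletion, and contraction are written $M|S$, $M\setminus S$, and $M/S$; elements of $S$ outside the ground set are ignored. A sequence has \textbf{no internal zeros} if its nonzero terms are consecutive. Piecewise linear functions are linear, and not merely affine, on the cones of a fan.

\section{Preliminaries: matroids and piecewise polynomials}\label{section:prelim}

This section contains no new results. Our reference for matroids is \cite{Oxl11}.

\subsection{Matroid quotients and greedy bases}

Let $\MM=(M_1,M_2)$ be a morphism. By the definition, the closure of a set in $M_2$ is contained in its closure in $M_1$. The pairs $\MM\setminus e=(M_1\setminus e,M_2\setminus e)$ and $\MM/e=(M_1/e,M_2/e)$ are again morphisms.

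Let $N$ be a matroid on $E$, and let $\sigma$ be an ordering of a set containing $E$. The \textbf{greedy basis} $B_\sigma(N)$ consists of the elements of $E$ that are not in the closure of their predecessors in $E$. We use two standard properties.
\begin{itemize}
\item[(G1)] The basis $B_\sigma(N)$ has maximum weight for every weighting of $E$ that weakly decreases along $\sigma$. All bases of maximum weight carry the same multiset of weights.
\item[(G2)] If $S$ is an initial segment of $\sigma$, then $B_\sigma(N)\cap S=B_\sigma(N|S)$ and $B_\sigma(N)\setminus S=B_\sigma(N/S)$.
\end{itemize}
We define two convex functions of $t\in\RR^E$ by taking maxima over the bases $B$ of $N$:
\[
\lambda_N(t):=\max_B\sum_{e\in B}t_e\qquad\text{and}\qquad\mu_N(t):=\max_B\sum_{e\in E\setminus B}(-t_e).
\]
If $t$ weakly decreases along $\sigma$, then both maxima are attained at $B_\sigma(N)$.

\subsection{Piecewise polynomials and their degrees}

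We follow \cite{Bri96, KP08}. A \textbf{piecewise polynomial} on $\RR^d$ is a continuous function $f$ that agrees with a real polynomial $f_\sigma$ on each maximal cone $\sigma$ of some complete unimodular fan. Such a function represents a class in the real Chow ring of the toric variety of the fan. Let $D_\sigma$ be the product of the $d$ primitive linear forms that define $\sigma$, each taken nonnegative on $\sigma$. Then
\begin{equation}\label{eqn:localization}
\sum_\sigma\frac{f_\sigma}{D_\sigma}
\end{equation}
is a polynomial that does not depend on the fan. Hence it vanishes if $f$ is homogeneous of degree less than $d$. If $f$ is homogeneous of degree $d$, it is a constant, denoted $\int f$, and this constant is the degree of the Chow class of $f$.

If $t$ is one of the coordinates and $f$ has degree $d-1$, then
\begin{equation}\label{eqn:restriction}
\int_{\RR^d}f\cdot\max(t,0)=\int_{\{t=0\}}f.
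\end{equation}
Indeed, on a sufficiently fine fan, $\max(t,0)$ is the class of a general fiber of the toric morphism to the projective line given by $t$. That fiber is the toric variety of the subfan in $\{t=0\}$.

\medskip
Let $J$ be a set of size $d+1$ with a distinguished element $o$, and put $W_J:=\{t\in\RR^J\mid t_o=0\}$. An ordering $\sigma=(\sigma_1,\ldots,\sigma_{d+1})$ of $J$ defines the \textbf{chamber} $t_{\sigma_1}\geq\cdots\geq t_{\sigma_{d+1}}$ of $W_J$. The chambers form the fan of the permutohedral variety, and
\[
D_\sigma=(t_{\sigma_1}-t_{\sigma_2})\cdots(t_{\sigma_d}-t_{\sigma_{d+1}}).
\]
Let $\mathcal P_J$ be the ring of piecewise polynomials on this fan. It contains the nonnegative convex functions
\[
\alpha:=-\min_{e\in J}t_e\qquad\text{and}\qquad\beta:=\max_{e\in J}t_e.
\]

\subsection{Hodge theory of Bergman fans}

For a matroid $K$ on $J$, let $\Gamma_K\in\mathcal P_J$ be the function that equals $\prod_{e\notin B_\sigma(K)}(-t_e)$ on the chamber of $\sigma$. This is the top Chern class of the tautological quotient class of $K$ in \cite{BEST23}.

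\begin{thm}\label{thm:hodge}\cite{AHK18, ADH23, BEST23}
Let $K$ be a loopless matroid of rank $m+1$ on $J$, and let $h_1,\ldots,h_m$ be convex piecewise linear functions on $W_J$.
\begin{enumerate}
\item We have $\int\Gamma_K\,h_1\cdots h_m\geq0$. This remains true if $h_1$ is replaced by any nonnegative piecewise linear function.
\item If $m\geq2$, the form $(h,h')\mapsto\int\Gamma_K\,hh'h_3\cdots h_m$ has at most one positive eigenvalue on any finite-dimensional space of piecewise linear functions.
\item For $s\leq m$ and convex piecewise linear $h,h'$, the numbers $a_k=\int\Gamma_K\,h^{s-k}(h')^k\,h_{s+1}\cdots h_m$ satisfy $a_ka_l\geq a_{k-1}a_{l+1}$ for $0<k\leq l<s$. In particular, they have no internal zeros.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how to read this off from the references. The Minkowski weight of $\Gamma_K$ is the Bergman fan of $K$ with all weights one \cite[Theorem 7.6]{BEST23}. Choose a projective unimodular refinement of the permutohedral fan on whose cones all functions involved are linear. Let $\Sigma$ be its subfan supported on the Bergman fan. Then $\int\Gamma_Kf$ is the degree of $f$ in the Chow ring of $\Sigma$.

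The Bergman fan is Lefschetz \cite{AHK18}, and therefore so is $\Sigma$ \cite[Theorem 1.6]{ADH23}. A Lefschetz fan and all of its stars satisfy the mixed Hodge--Riemann relations; see \cite[\S5]{ADH23} and \cite{Cat08}. For strictly convex functions, the relations in degree zero, on $\Sigma$ and on the stars of its rays, give (1). The relations in degree one give (2). The sequence in (3) is then positive and log-concave, which gives (3). The statements for convex functions follow by taking limits.
\end{proof}

More general statements of this kind, for projective bundles and Schubert classes, are proved in \cite{LP26, Li26}. We will not need them.

\section{A deformed Chern class and a fundamental computation}\label{section:fundcomp}

Fix a morphism $\MM=(M_1,M_2)$ on $[n]$, and put $g:=r_2-r_1$. We treat two settings at once.
\begin{itemize}
\item[(A)] $J=\{0\}\sqcup[n]$ and $o=0$, with $(x,y)\in[0,1]^2$.
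\item[(B)] $J=[n]$ and $o=n$, with $x=y=0$ and $g\geq1$.
\end{itemize}
In both, let $d:=|J|-1$ and $s:=d-n+g$. So $(d,s)=(n,g)$ in (A), and $(d,s)=(n-1,g-1)$ in (B).

\begin{defn}
Let $\phi(t):=\max(t,(1-x)t)$ and $\psi(t):=\max(-t,-(1-y)t)$. Define $\Phi=\Phi_\MM$ on the chamber of $\sigma$ by
\[
\Phi:=\prod_{e\in B_\sigma(M_1)}\phi(t_e)\prod_{e\in[n]\setminus B_\sigma(M_2)}\psi(t_e).
\]
\end{defn}

The function $\phi$ weakly increases and $\psi$ weakly decreases, so $\Phi$ is continuous by (G1). Each $t_e$ has a constant sign on each chamber, because $t_o=0$. Hence $\Phi\in\mathcal P_J$, and it is homogeneous of degree $n-g=d-s$.

\begin{prop}\label{prop:positivity}
Theorem \ref{thm:hodge} holds with $\Phi$ in place of $\Gamma_K$ and $s$ in place of $m$.
\end{prop}

\begin{proof}
The three statements are closed conditions on $(x,y)$, so we may assume that $\theta x$ and $\theta y$ are integers for a positive integer $\theta$. Let $N$ be the matroid obtained from $M_1\oplus M_2^*$ by replacing each element by two parallel copies, and each loop by two loops. Its ground set $F$ has $4n$ elements, and it has no coloops. Define an integral linear map $\ell\colon W_J\to\RR^F$ as follows. The two copies of $e$ in $M_1$ get the coordinates $\theta t_e$ and $\theta(1-x)t_e$. The two copies of $e$ in $M_2^*$ get $-\theta t_e$ and $-\theta(1-y)t_e$.

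The heavier copies have weights $\theta\phi(t_e)$ and $\theta\psi(t_e)$. On the chamber of $\sigma$, property (G1) shows that $B_\sigma(M_1)$ has maximum $\phi$-weight in $M_1$, and that $[n]\setminus B_\sigma(M_2)$ has maximum $\psi$-weight in $M_2^*$. So the product of the weights in a basis of $N$ of maximum $\ell(t)$-weight is $\theta^{n-g}\Phi(t)$.

Let $K$ be the direct sum of $N^*$ and the free matroid on $J$. It is loopless of rank $4n+s+1$. Write the points of $W_{J\sqcup F}=W_J\times\RR^F$ as $(t,t')$. By the previous paragraph, $\Gamma_K(t,-\ell(t))=\theta^{n-g}\Phi(t)$. Applying \eqref{eqn:restriction} repeatedly in the integral coordinates $(t,t'+\ell(t))$, we get
\[
\theta^{n-g}\int_{W_J}\Phi f=\int_{W_{J\sqcup F}}\Gamma_K\,f\prod_{a\in F}\max\big(t'_a+\ell_a(t),0\big)
\]
for every piecewise polynomial $f$ of degree $s$ on $W_J$. The $4n$ factors in the product are convex, so Theorem \ref{thm:hodge} applies to the right-hand side.
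\end{proof}

We now compute the products of $\Phi$ with powers of $\alpha$ and $\beta$. The argument is modeled on the deletion-contraction proof of \cite[Theorem A]{BEST23}.

\begin{prop}\label{prop:formula}
In setting (A) and setting (B) respectively, we have
\[
c_k(x,y)=\int\Phi\,\alpha^{r_2-k}\beta^{k-r_1}\qquad\text{and}\qquad b_k=\int\Phi\,\alpha^{r_2-1-k}\beta^{k-r_1}.
\]
\end{prop}

\begin{proof}
We begin with (A). For formal variables $u$ and $v$, put $H_m:=\sum_{i+j=m}(u\alpha)^i(v\beta)^j$ and $F_\MM:=\Phi_\MM H_g$. We must show that $\int F_\MM$ equals
\[
G_\MM:=\sum_{S\subseteq[n]}(x-1)^{r_1-r_1(S)}(y-1)^{|S|-r_2(S)}\,u^{g-r_2(S)+r_1(S)}\,v^{r_2(S)-r_1(S)}.
\]
Both are $1$ when $n=0$. For $n\geq1$, fix $e\in[n]$ and define
\[
\kappa'':=\begin{cases}
0&e\text{ is a loop of }M_2,\\
v&e\text{ is a loop of }M_1\text{ only},\\
x&e\text{ is a coloop of }M_1,\\
1&\text{otherwise},
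\end{cases}
\qquad
\kappa':=\begin{cases}
0&e\text{ is a coloop of }M_1,\\
u&e\text{ is a coloop of }M_2\text{ only},\\
y&e\text{ is a loop of }M_2,\\
1&\text{otherwise}.
\end{cases}
\]
Split the sum $G_\MM$ according to whether $e\in S$, and note that $\MM/e=\MM\setminus e$ if $e$ is a loop of $M_2$ or a coloop of $M_1$. This gives $G_\MM=\kappa''G_{\MM/e}+\kappa'G_{\MM\setminus e}$. We prove the same recursion for $\int F_\MM$.

Fix an ordering $\tau=(\tau_1,\ldots,\tau_n)$ of $J\setminus e$. For $0\leq a\leq n$, let $\tau^a$ be the ordering of $J$ obtained by inserting $e$ after the first $a$ entries. Put $R_a:=1/(t_e-t_{\tau_a})$ for $1\leq a\leq n$, and $R_0=R_{n+1}:=0$. Then
\[
\rho_a:=D_\tau/D_{\tau^a}=R_{a+1}-R_a.
\]
By \eqref{eqn:localization}, the constant $\int F_\MM$ equals $\sum_\tau Z_\tau/D_\tau$, where $Z_\tau:=\sum_{a=0}^n\rho_a(F_\MM)_{\tau^a}$. Since $D_\tau$ does not involve $t_e$, it suffices to prove
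\begin{equation}\label{eqn:goal}
Z_\tau|_{t_e=0}=\kappa''(F_{\MM/e})_\tau+\kappa'(F_{\MM\setminus e})_\tau.
\end{equation}

For $i=1,2$, let $a_i$ be the least $a$ such that $\{\tau_1,\ldots,\tau_a\}\setminus\{0\}$ spans $e$ in $M_i$. Thus $a_i=0$ if $e$ is a loop, and we put $a_i=n+1$ if $e$ is a coloop. Since $\MM$ is a morphism, $a_1\leq a_2$. Let $p$ be the index with $\tau_p=0$, and note that $p\neq a_1,a_2$.

The greedy basis of $M_i$ for $\tau^a$ is $B_\tau(M_i/e)\cup e$ if $a<a_i$, and it is $B_\tau(M_i\setminus e)$ if $a\geq a_i$. If $1\leq a_i\leq n$, then $B_\tau(M_i\setminus e)=B_\tau(M_i/e)\sqcup\{\tau_{a_i}\}$; otherwise these two bases coincide. Write $\Phi''$ and $\Phi'$ for $\Phi_{\MM/e}$ and $\Phi_{\MM\setminus e}$ on the chamber of $\tau$, and put
\[
\Psi:=\prod_{f\in B_\tau(M_1\setminus e)}\phi(t_f)\prod_{f\in([n]\setminus e)\setminus B_\tau(M_2/e)}\psi(t_f).
\]
On the chamber of $\tau^a$ we then have
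\[
\Phi_\MM=\phi(t_e)\Phi''\ \text{ if } a<a_1,\qquad\Phi_\MM=\Psi\ \text{ if } a_1\leq a<a_2,\qquad\Phi_\MM=\psi(t_e)\Phi'\ \text{ if } a\geq a_2.
\]
From now on, $H_g$ and $H_{g-1}$ denote the polynomials for the chamber of $\tau$, and $H^a$ denotes the polynomial $H_g$ for the chamber of $\tau^a$. We have $H^a=H_g$ for $0<a<n$. In $H^0$ the value $\beta=t_{\tau_1}$ is replaced by $t_e$, and in $H^n$ the value $\alpha=-t_{\tau_n}$ is replaced by $-t_e$. Therefore
\begin{equation}\label{eqn:ends}
\rho_0(H^0-H_g)|_{t_e=0}=vH_{g-1}\qquad\text{and}\qquad\rho_n(H^n-H_g)|_{t_e=0}=uH_{g-1}.
\end{equation}
We compute the contribution of each of the three ranges of $a$ to $Z_\tau|_{t_e=0}$.

\smallskip
\emph{The range $a<a_1$.} Here $\Phi_\MM$ is divisible by $t_e$, so only the terms containing $R_p=1/t_e$ survive. They come from $a=p-1$, where $\phi(t_e)=t_e$, and from $a=p$, where $\phi(t_e)=(1-x)t_e$. Both indices are in the range if $p<a_1$, and neither is if $p>a_1$. At $t_e=0$ we have $H^{p-1}=H^p=H_g$. So the contribution is $x\Phi''H_g$ if $p<a_1$, and zero otherwise.

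\smallskip
\emph{The range $a\geq a_2$.} In the same way, the contribution is $y\Phi'H_g$ if $p>a_2$, and zero otherwise.

\smallskip
\emph{The range $a_1\leq a<a_2$.} Replacing each $H^a$ by $H_g$ gives the telescoping sum $(R_{a_2}-R_{a_1})\Psi H_g$. By \eqref{eqn:ends}, we must add $v\Psi H_{g-1}$ if $a_1=0<a_2$, and $u\Psi H_{g-1}$ if $a_1<a_2=n+1$.

\smallskip
We collect the terms attached to $a_1$. Suppose $1\leq a_1\leq n$. Then $\Psi=\phi(t_{\tau_{a_1}})\Phi''$, so the value of $-R_{a_1}\Psi$ at $t_e=0$ is $\Phi''$ if $p>a_1$, and $(1-x)\Phi''$ if $p<a_1$. Together with the first range, we get $\Phi''H_g$ in both cases. If $a_1=n+1$, we get $x\Phi''H_g$. If $a_1=0<a_2$, then $\Psi=\Phi''$ and we get $v\Phi''H_{g-1}$; in this case the ranks in $\MM/e$ differ by $g-1$. If $a_1=a_2=0$, we get zero. So these terms always sum to $\kappa''(F_{\MM/e})_\tau$.

The terms attached to $a_2$ behave symmetrically. If $1\leq a_2\leq n$, then $\Psi=\psi(t_{\tau_{a_2}})\Phi'$, and the value of $R_{a_2}\Psi$ is $\Phi'$ if $p<a_2$ and $(1-y)\Phi'$ if $p>a_2$, for a total of $\Phi'H_g$. The cases $a_2=0$, $a_1<a_2=n+1$, and $a_1=a_2=n+1$ give $y\Phi'H_g$, $u\Phi'H_{g-1}$, and zero. So these terms sum to $\kappa'(F_{\MM\setminus e})_\tau$. This proves \eqref{eqn:goal}, and with it the formula in (A).

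\smallskip
For (B), take $x=y=0$ in (A), and group the chambers as above, now inserting the element $e=0$ into an ordering $\tau$ of $[n]$. The polynomial $\Phi_\MM$ does not depend on the position of $0$, and $\sum_a\rho_a=0$. So \eqref{eqn:ends} gives
\[
G_\MM=(u+v)\sum_\tau\frac{(\Phi_\MM H_{g-1})_\tau}{D_\tau}.
\]
Setting $t_n=0$ turns the sum into $\int\Phi H_{g-1}$ in setting (B). Comparing with \eqref{eqn:reduced} finishes the proof.
\end{proof}

\section{Integration by parts on the permutohedral variety}\label{section:vectorfield}

The goal of this section is Theorem \ref{thm:key}, from which all of our inequalities follow.

\subsection{A quadratic vector field}

Consider the derivation
\[
L:=\sum_{e\in J\setminus o}t_e^2\frac{\partial}{\partial t_e}.
\]
For all $e,f\in J$ we have $L(t_e-t_f)=(t_e+t_f)(t_e-t_f)$. So $L$ preserves the ideal of every wall between two chambers, and applying it chamber by chamber gives a derivation of $\mathcal P_J$ that raises degrees by one. Related operators on the cohomology of flag varieties appear in \cite{HPSW20}.

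\begin{lem}\label{lem:parts}
If $f\in\mathcal P_J$ is homogeneous of degree $d-1$, then $\int\big(Lf+(\beta-\alpha)f\big)=0$.
\end{lem}

\begin{proof}
On the chamber of $\sigma$ we have
\[
\frac{LD_\sigma}{D_\sigma}=\sum_{a=1}^d(t_{\sigma_a}+t_{\sigma_{a+1}})=2\sum_{e\in J}t_e-\beta+\alpha.
\]
Apply $L$ to the identity $\sum_\sigma f_\sigma/D_\sigma=0$. The linear form $2\sum_et_e$ does not depend on $\sigma$, so its contribution vanishes by the same identity. What remains is the claim.
\end{proof}

The next identity will bound the error term that $L$ produces. For a nonempty proper subset $S\subset J$, define the nonnegative piecewise linear function
\[
\xi_S:=\max\Big(0,\ \min_{e\in S}t_e-\max_{e\notin S}t_e\Big).
\]
On the chamber of $\sigma$, it equals $t_{\sigma_a}-t_{\sigma_{a+1}}$ if $S=\{\sigma_1,\ldots,\sigma_a\}$, and it vanishes if $S$ is not an initial segment.

\begin{lem}\label{lem:effective}
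On the chamber of $\sigma$, we have
\[
\sum_{e\in B_\sigma(M_1)}t_e(\beta-t_e)+\sum_{e\in[n]\setminus B_\sigma(M_2)}(-t_e)(\alpha+t_e)=\sum_S\xi_S\big(\lambda_{M_1/S}+\mu_{M_2|S}\big).
\]
\end{lem}

\begin{proof}
Substitute $\beta-t_e=\sum_{S\not\ni e}\xi_S$ and $\alpha+t_e=\sum_{S\ni e}\xi_S$. The coefficient of $\xi_S$ on the left becomes
\[
\sum_{e\in B_\sigma(M_1)\setminus S}t_e+\sum_{e\in(S\cap[n])\setminus B_\sigma(M_2)}(-t_e).
\]
Only initial segments $S$ matter, and for those this equals $\lambda_{M_1/S}+\mu_{M_2|S}$ by (G2).
\end{proof}

\subsection{The Hodge index theorem for three classes}

\begin{thm}\label{thm:key}
In setting (A) or (B), let $r_1<k<r_1+s$, and put $j:=k-r_1-1$ and $i:=s-2-j$. Write $\langle f\rangle:=\int\Phi\,\alpha^i\beta^jf$ for $f$ of degree two, and let
\[
A:=\langle\alpha^2\rangle,\qquad B:=\langle\alpha\beta\rangle,\qquad C:=\langle\beta^2\rangle.
\]
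Then
\[
k\,(B^2-AC)\geq A(B+C)\qquad\text{and}\qquad(d-k)(B^2-AC)\geq C(A+B).
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:positivity}, we have $\langle hh'\rangle\geq0$ whenever $h'$ is convex and $h$ is convex or nonnegative. In particular $A,B,C\geq0$. Define the convex functions
\[
\gamma^+:=\lambda_{M_1}+(j+1)\beta\qquad\text{and}\qquad\gamma^-:=\mu_{M_2}+(i+1)\alpha,
\]
and put $\delta:=\gamma^+-\gamma^-$. Since $r_1+j+1=k$ and $(n-r_2)+i+1=d-k$, we have the pointwise bounds
\begin{equation}\label{eqn:pointwise}
\gamma^+\leq k\beta\qquad\text{and}\qquad\gamma^-\leq(d-k)\alpha.
\end{equation}

\emph{Step 1: the products of $\delta$.} On each chamber, $\Phi$ is a constant multiple of the monomial $\prod_{e\in B_\sigma(M_1)}t_e\prod_{e\in[n]\setminus B_\sigma(M_2)}t_e$. Hence $L\Phi=(\lambda_{M_1}-\mu_{M_2})\Phi$. We also have $L\alpha=-\alpha^2$ and $L\beta=\beta^2$. For $h\in\mathcal P_J$ of degree one, Lemma \ref{lem:parts} with $f=\Phi\alpha^i\beta^jh$ therefore reads $\langle\delta h\rangle=-\langle Lh\rangle$. Taking $h=\alpha,\beta,\delta$, and writing $Y:=\langle L\delta\rangle$, we obtain
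\begin{equation}\label{eqn:products}
\langle\delta\alpha\rangle=A,\qquad\langle\delta\beta\rangle=-C,\qquad\langle\delta^2\rangle=-Y.
\end{equation}
By \eqref{eqn:pointwise} and \eqref{eqn:products}, we have $A\leq\langle\gamma^+\alpha\rangle\leq kB$ and $C\leq\langle\gamma^-\beta\rangle\leq(d-k)B$. This proves the theorem when $AC=0$. We assume from now on that $A,C>0$.

\smallskip
\emph{Step 2: two bounds on $Y$.} On the chamber of $\sigma$,
\[
L\delta=\sum_{e\in B_\sigma(M_1)}t_e^2+(j+1)\beta^2+\sum_{e\in[n]\setminus B_\sigma(M_2)}t_e^2+(i+1)\alpha^2.
\]
So $\gamma^+\beta+\gamma^-\alpha-L\delta$ is the function in Lemma \ref{lem:effective}, which is a sum of products of a nonnegative function and a convex function. It follows that $Y\leq\langle\gamma^+\beta\rangle+\langle\gamma^-\alpha\rangle$. By \eqref{eqn:products}, the right-hand side equals both $\langle\gamma^+(\alpha+\beta)\rangle-A$ and $\langle\gamma^-(\alpha+\beta)\rangle-C$. Now \eqref{eqn:pointwise} gives
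\begin{equation}\label{eqn:Ybound}
Y\leq k(B+C)-A\qquad\text{and}\qquad Y\leq(d-k)(A+B)-C.
\end{equation}

\emph{Step 3: the Hodge index theorem.} The Gram matrix of $\alpha,\beta,\delta$ is
\begin{equation}\label{eqn:gram}
\begin{pmatrix}A&B&A\\B&C&-C\\A&-C&-Y\end{pmatrix}.
\end{equation}
By Proposition \ref{prop:positivity} and $A>0$, this matrix and its upper left $2\times2$ block each have exactly one positive eigenvalue. So $\Delta:=B^2-AC\geq0$, and the determinant of \eqref{eqn:gram} is nonnegative. The latter says
\[
Y\Delta\geq AC(A+2B+C).
\]
Substituting the two bounds \eqref{eqn:Ybound}, we get
\begin{align*}
k(B+C)\Delta&\geq A\Delta+AC(A+2B+C)=A(B+C)^2,\\
(d-k)(A+B)\Delta&\geq C\Delta+AC(A+2B+C)=C(A+B)^2.
\end{align*}
Dividing by $B+C$ and by $A+B$ gives the theorem.
\end{proof}

\begin{eg}
Let $\MM=(U_{0,3},U_{2,3})$ and $k=1$ in setting (A), so that $(A,B,C)=(1,3,2+y)$. With $\mu=-\min(t_1,t_2,t_3)$, we have $\Phi=(1-y)\mu+y\alpha$ and $\delta=\beta-\alpha-\mu$. Since $\int\mu^3=0$ and $\int\alpha\mu^2=1$, we get $Y=\langle\alpha^2+\beta^2+\mu^2\rangle=3+2y$. The first bound in \eqref{eqn:Ybound} reads $3+2y\leq4+y$, and the determinant of \eqref{eqn:gram} is $3(1-y^2)$. Both estimates are tight at $y=1$ and would fail for $y>1$.
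\end{eg}

\section{Inequalities for the Las Vergnas Tutte polynomial}\label{section:inequalities}

\subsection{Morphisms of matroids}

\begin{thm}\label{thm:main}
Let $\MM$ be a morphism of matroids on $[n]$, and let $(x,y)\in[0,1]^2$. The sequence $c_k$ is nonnegative and has no internal zeros, and for $r_1<k<r_2$ we have
\begin{align}
k\,(c_k^2-c_{k-1}c_{k+1})&\geq c_{k-1}(c_k+c_{k+1}),\label{eqn:first}\\
(n-k)\,(c_k^2-c_{k-1}c_{k+1})&\geq c_{k+1}(c_{k-1}+c_k).\label{eqn:second}
\end{align}
Moreover, the numbers $\widetilde c_k=c_k/\binom nk$ satisfy $\widetilde c_k^{\,2}\geq\widetilde c_{k-1}\widetilde c_{k+1}$. When $c_k\neq0$, equality holds here if and only if $\widetilde c_{k-1}=\widetilde c_k=\widetilde c_{k+1}$.
\end{thm}

\begin{proof}
We work in setting (A). Nonnegativity and the absence of internal zeros follow from Propositions \ref{prop:positivity} and \ref{prop:formula}. The numbers $A,B,C$ in Theorem \ref{thm:key} are $c_{k-1},c_k,c_{k+1}$, which gives \eqref{eqn:first} and \eqref{eqn:second}.

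The remaining statements are clear if $AC=0$, so let $A,C>0$. Then $\Delta=B^2-AC$ is positive by \eqref{eqn:first}, and so is $B$. We rewrite \eqref{eqn:first} and \eqref{eqn:second} as
\begin{equation}\label{eqn:pair}
k\Delta-AC\geq AB\qquad\text{and}\qquad(n-k)\Delta-AC\geq BC.
\end{equation}
Their product is $k(n-k)\Delta^2-nAC\Delta+A^2C^2\geq AC(\Delta+AC)$, that is, $k(n-k)\Delta\geq(n+1)AC$. Equivalently,
\[
B^2\geq\frac{(k+1)(n-k+1)}{k(n-k)}\,AC,
\]
which is $\widetilde c_k^{\,2}\geq\widetilde c_{k-1}\widetilde c_{k+1}$. If equality holds, then it holds in both parts of \eqref{eqn:pair}. Substituting $\Delta=\frac{(n+1)AC}{k(n-k)}$ there gives $(k+1)C=(n-k)B$ and $(n-k+1)A=kB$. This says $\widetilde c_{k-1}=\widetilde c_k=\widetilde c_{k+1}$. The converse is immediate.
\end{proof}

\begin{thm}\label{thm:beta}
The conclusions of Theorem \ref{thm:main} hold for the sequence $b_{r_1},\ldots,b_{r_2-1}$, with $n-1$ in place of $n$. In particular, $b_k/\binom{n-1}{k}$ is log-concave, and \cite[Conjecture 7.10]{DES21} is true.
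\end{thm}

\begin{proof}
The sequence is empty if $g=0$. Otherwise, repeat the previous proof in setting (B), where $d=n-1$ and $r_1<k<r_2-1$. The conjecture asserts the log-concavity of the coefficients of the reduced beta polynomial
\[
\frac{(-1)^g\,\LVT_\MM(0,0,-q)}{q-1}=\sum_k(-1)^{k-r_1}b_k\,q^{r_2-1-k}.
\]
This follows from the log-concavity of $b_k$.
\end{proof}

\begin{prop}\label{prop:sharp}
For every $(x,y)\in\RR^2\setminus[0,1]^2$, there is a morphism for which the sequence $c_k$ has a negative term or is not log-concave.
\end{prop}

\begin{proof}
The morphisms $(U_{1,1},U_{1,1})$ and $(U_{0,1},U_{0,1})$ have polynomials $x$ and $y$. This settles the cases $x<0$ and $y<0$. If $y>1$, then $(U_{0,n},U_{2,n})$ has
\[
c_0=1,\qquad c_1=n,\qquad c_2=\frac{y^n-1-n(y-1)}{(y-1)^2},
\]
so $c_0c_2>c_1^2$ for large $n$. If $x>1$, then $(U_{n-2,n},U_{n,n})$ gives the same three numbers in reverse order, with $x$ in place of $y$.
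\end{proof}

\subsection{Independent sets and characteristic polynomials}

We now specialize to $\MM=(U_{0,n},M)$.

\begin{cor}\label{cor:matroid}
Let $M$ be a loopless matroid of rank $r$, and let $a_k$ be either $I_k$ or $w_k$. Then the ratios $m_k=ka_k/a_{k-1}$ satisfy $m_{k+1}\leq m_k-1$ for $0<k<r$.
\end{cor}

\begin{proof}
The numbers $a_0,\ldots,a_r$ are positive. Inequality \eqref{eqn:first}, at $y=1$ or $y=0$, reads
\[
ka_k^2\geq(k+1)a_{k-1}a_{k+1}+a_{k-1}a_k.
\]
Divide by $a_{k-1}a_k$.
\end{proof}

\begin{rem}
Both sequences count the $k$-element faces of a simplicial complex on $[n]$, namely the independence complex and the broken circuit complex. For any complex, $a_k/\binom nk=a_{k+1}/\binom n{k+1}>0$ forces every $(k+1)$-set containing a $k$-element face to be a face, and hence every $(k+1)$-set to be a face. So by Theorem \ref{thm:main}, ultra-log-concavity is an equality at an index $0<k<r$ exactly when $M$ has no circuit of size at most $k+1$ in the case of $I_k$, or at most $k+2$ in the case of $w_k$. For $I_k$, this recovers a theorem of Murai, Nagaoka, and Yazawa \cite{MNY21}.
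\end{rem}

\begin{rem}
Intermediate values of $y$ also have an enumerative meaning. Let $M$ be realized by nonzero linear forms $f_1,\ldots,f_n$ over $\mathbb F_q$, and consider the hyperplanes $\{f_e=z_e\}$ with $z\in\mathbb F_q^n$ uniformly random. Those indexed by $S$ have a common point with probability $q^{\rk(S)-|S|}$. By Whitney's formula, $c_k(x,1-q^{-1})$ is then the expected $k$-th unsigned coefficient of the characteristic polynomial of this arrangement. These expectations therefore satisfy Theorem \ref{thm:main}.
\end{rem}

\begin{cor}\label{cor:correlation}
Let $M$ be a matroid, let $\lambda>0$, and choose an independent set $I$ with probability proportional to $\lambda^{|I|}$. Then
\[
\Var|I|\leq\frac{\EE|I|}{1+\lambda}\qquad\text{and}\qquad\sum_{e\neq f}\PP(e,f\in I)\leq\sum_{e\neq f}\PP(e\in I)\,\PP(f\in I).
\]
\end{cor}

\begin{proof}
We may delete the loops and assume $r\geq1$. Put $m_k=kI_k/I_{k-1}$ for $1\leq k\leq r+1$, so that $m_r\geq1$ and $m_{r+1}=0$. By Corollary \ref{cor:matroid}, the function $k\mapsto k+m_{k+1}$ weakly decreases on $\{0,\ldots,r\}$. With $X:=|I|$, Chebyshev's association inequality gives $\Cov(X,X+m_{X+1})\leq0$.

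The identity $\lambda m_{k+1}\PP(X=k)=(k+1)\PP(X=k+1)$ gives
\[
\lambda\,\EE[m_{X+1}]=\EE X\qquad\text{and}\qquad\lambda\,\EE[Xm_{X+1}]=\EE[X(X-1)].
\]
Hence $\lambda\Cov(X,X+m_{X+1})=(1+\lambda)\Var X-\EE X$, and the first inequality follows.

Let $p_e:=\PP(e\in I)$. Removing $e$ from an independent set leaves it independent, so $p_e\leq\lambda(1-p_e)$, that is, $1-p_e\geq1/(1+\lambda)$. Therefore
\[
\Var X\leq\sum_e\frac{p_e}{1+\lambda}\leq\sum_ep_e(1-p_e).
\]
Since $\Var X=\sum_ep_e(1-p_e)+\sum_{e\neq f}\big(\PP(e,f\in I)-p_ep_f\big)$, the second inequality follows.
\end{proof}

For a graphic matroid and $\lambda=1$, the set $I$ is a uniformly random forest. Applying the corollary to the dual matroid and taking complements gives the second inequality for a uniformly random connected spanning subgraph of a connected graph, which is the other model in the conjecture of \cite{GW04}.

\section{Future directions}\label{section:future}

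We close with two questions that our argument does not answer.

\subsection{Longer flags}

A flag matroid $(M_1,\ldots,M_l)$ has nested greedy bases. One can imitate $\Phi$ by leaving out one layer $B_\sigma(M_{i+1})\setminus B_\sigma(M_i)$ and giving each of the other layers its own pair of slopes. The result is still a multiple of a monomial on each chamber, as Step 1 of Theorem \ref{thm:key} requires. However, the construction in Proposition \ref{prop:positivity} no longer applies.

\begin{ques}
For which slopes does this class satisfy the Hodge index theorem?
\end{ques}

We have not addressed the other problem on flag matroids posed in \cite[Question 7.5]{DES21}, which asks for an analogue of Speyer's $g$-polynomial that bounds the complexity of flag matroid subdivisions.

\subsection{The random cluster model}

The measure in Corollary \ref{cor:correlation} is the limit as $q\to0$ of the measure that gives a subset $S\subseteq[n]$ the weight $q^{|S|-\rk(S)}\lambda^{|S|}$.

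\begin{ques}
For $0<q<1$, are the elements of every matroid negatively correlated on average under this measure?
\end{ques}

\end{document}
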